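\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Quantum fool's crowns and Virasoro modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c=1+6(b+b^{-1})^2>28$. We restrict a positive energy representation of $\Diff(S^1)$ of central charge $c$ to the stabilizer of $n$ points and compute the commutant. It is the Chekhov--Fock quantization, with $q=e^{i\pi b^2}$, of a Teichm\"uller space: that of the fool's crown with $n$ bordered cusps for lowest weights $h\ge (c-1)/24$, and that of the ideal $n$-gon for the vacuum. Flips are given by the quantum dilogarithm, and as the cusps become dense the quantum shear coordinates generate all operators on the Virasoro module. This proves a quantum form of the continuum limit of crowns proposed by Chekhov, and answers a question of Weiner for these representations. For the proof we construct screening charges as self-adjoint operators and show that the local Virasoro algebra is exactly their commutant.
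\end{abstract}

\maketitle

\section{Introduction}

A hole of a hyperbolic surface can be given additional structure in two ways. Attaching $n$ bordered cusps gives a finite-dimensional Teichm\"uller space \cite{CM}. Attaching a parametrized ideal boundary, or trumpet, gives a Virasoro coadjoint orbit \cite{AM}. Chekhov \cite{Ch} called the first object a \emph{fool's crown} and derived the second from it, heuristically, as the limit $n\to\infty$: his action produces the Schwarzian, and the Goldman form turns into the symplectic form of the orbit. The crown volumes have since been computed \cite{HT}, related volumes are studied in \cite{GS}, and the Schwarzian integral has been constructed as a measure \cite{BLW}.

Both objects have a quantization. For Teichm\"uller spaces it is due to Chekhov and Fock \cite{CF} and to Kashaev \cite{Ka}. For the orbits it is given by unitary Virasoro modules. Since the work of H.~Verlinde \cite{Ve}, quantum Teichm\"uller theory has been expected to be a part of Virasoro representation theory at $c=1+6(b+b^{-1})^2$. We prove this for crowns and discs. The relation is exact at every finite $n$, and the continuum limit follows from it.

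Throughout,
\[
0<b<1/\sqrt2,\qquad \hbar=2\pi b^2,\qquad c=1+6(b+b^{-1})^2 .
\]
Thus $c$ is any number greater than $28$.

\subsection{Quantum shear coordinates}
Commutators are understood in Weyl form: $[A,B]=i\kappa$ means $e^{itA}Be^{-itA}=B-\kappa t$. Real linear combinations of such operators are the generators of one-parameter subgroups of the Heisenberg group. Sums of positive operators are form sums.

We use one property of Faddeev's quantum dilogarithm \cite{Fa}, proved for $0<\hbar<\pi$ in \cite{Wo}. There is a continuous nonconstant function $\Phi:\R\to U(1)$ with $\Phi(-\infty)=1$ such that
\begin{equation}\label{dilog}
e^A+e^{A+B}=\Phi(B)^{\pm1}e^A\,\Phi(B)^{\mp1}\qquad\text{if }[A,B]=\pm i\hbar .
\end{equation}

A crown of circumference $P$ is described by an increasing sequence $F_j$ of cusp positions with $F_{j+n}=e^PF_j$. Its shear coordinates are defined by $e^{y_j}=(F_{j+1}-F_j)/(F_j-F_{j-1})$. The quantum crown is given by self-adjoint operators $y_j$, $j\in\mathbb Z/n$, with
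\begin{equation}\label{crown}
[y_j,y_k]=i\hbar(\delta_{k,j+1}-\delta_{k,j-1}),\qquad y_1+\dots+y_n=P .
\end{equation}
For $n\ge3$, removing the $j$th cusp deletes $y_j$ and replaces its two neighbors by
\begin{equation}\label{remove}
e^{y'_{j-1}}=e^{y_{j-1}}+e^{y_{j-1}+y_j},\qquad e^{-y'_{j+1}}=e^{-y_{j+1}}+e^{-y_{j+1}-y_j}.
\end{equation}
These are the Chekhov--Fock flip formulas. For a triangulated ideal $n$-gon there is one shear operator for each of the $n-3$ diagonals, with commutation and flip rules of the same kind.

\subsection{Stabilizers of points in Virasoro modules}
Let $U_h$ be the irreducible projective unitary representation of the orientation preserving group $\Diff(S^1)$ with central charge $c$ and lowest weight $h$ \cite{GW}. For a finite set $X\subset S^1$ let $G_X$ be the subgroup fixing every point of $X$. Classically, the functions on the trumpet orbit that are invariant under $G_X$ are the functions on the Teichm\"uller space of the crown with cusps at $X$. Their quantum counterpart is the commutant $U_h(G_X)'$.

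This commutant is also an object of algebraic conformal field theory. Buchholz and Schulz-Mirbach \cite{BS} found that for $c>1$ the Virasoro algebra of an interval is not generated by those of its two halves. Weiner \cite{We} proved that $U_h|_{G_X}$ is irreducible for $|X|=1$, and for $|X|\le3$ if $h=0$. He gave examples of reducibility for $|X|\ge2$ and left the other cases open.

\subsection{The main results and the structure of the paper}

\begin{theorem}[Crowns]\label{th:crown}
Let $P\in\R$ and $h=\frac{c-1}{24}+\frac{P^2}{8\pi\hbar}$. For every set $X\subset S^1$ of $n\ge2$ points there are self-adjoint operators $y^X_x$, $x\in X$, on the space of $U_h$ with the following properties.
\begin{enumerate}
\item[(a)] Numbered in cyclic order, they satisfy \eqref{crown}. Removing a point of $X$ changes them by \eqref{remove}. Moreover, $U_h(\gamma)y^X_xU_h(\gamma)^*=y^{\gamma X}_{\gamma x}$ for all $\gamma\in\Diff(S^1)$.
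\item[(b)] They generate the commutant $U_h(G_X)'$. This algebra is isomorphic to $B(L^2(\R^k))$ for $n=2k+1$ and to $L^\infty(\R)\otimes B(L^2(\R^{k-1}))$ for $n=2k$.
\item[(c)] If $X_1\subset X_2\subset\cdots$ have dense union, the operators $y^{X_m}_x$ generate the algebra of all bounded operators.
\end{enumerate}
\end{theorem}

\begin{theorem}[Discs]\label{th:disc}
On the space of $U_0$ there are self-adjoint operators $Z_{1234}=Z(x_1,x_2,x_3,x_4)$, one for each positively ordered quadruple of points of $S^1$, with the following properties.
\begin{enumerate}
\item[(a)] They are covariant under $\Diff(S^1)$, and $Z_{2341}=-Z_{1234}$. Ideal quadrilaterals with disjoint interiors give commuting operators. For five positively ordered points,
\begin{equation}\label{pent}
[Z_{1235},Z_{2345}]=i\hbar,\qquad e^{Z_{1245}}=e^{Z_{1235}}+e^{Z_{1235}+Z_{2345}} .
\end{equation}
\item[(b)] Attach $Z_{1234}$ to the diagonal $x_2x_4$ of its quadrilateral. For any triangulation of the ideal polygon with vertex set $X$, $|X|=n\ge3$, the operators of the $n-3$ diagonals generate $U_0(G_X)'$.
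\item[(c)] For every arc $I$, the operators $Z$ with all four points in $I$ generate the same von Neumann algebra as the diffeomorphisms supported in $I$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For $c>28$, the restriction $U_0|_{G_X}$ is irreducible if and only if $|X|\le3$. For $h\ge(c-1)/24$, the restriction $U_h|_{G_X}$ is irreducible if and only if $|X|\le1$.
\end{corollary}

Several ideas behind the proof come from the physics literature. Gervais and Neveu \cite{GN} and Faddeev and Takhtajan \cite{FT} related the Liouville field to $q$-commuting variables and to a lattice Virasoro algebra. Teschner \cite{Te} treated screening charges of adjacent intervals as positive $q$-commuting operators and added them with the quantum dilogarithm. The description of the Virasoro algebra as the kernel of a screening operator is standard for vertex algebras \cite{FF}. What is needed here are statements about self-adjoint operators and von Neumann algebras. To our knowledge these statements, and the computation of the commutants, are new.

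Section~\ref{s:field} recalls the free field. In Section~\ref{s:cyclic} we prove that the Virasoro vacuum module fills the whole Fock space on the line. In Section~\ref{s:length} we construct the screening charge $Q(I)$, which is the quantum version of $F_{j+1}-F_j$. In Section~\ref{s:screen} we show that its commutant among the currents in $I$ is the Virasoro algebra of $I$. Crowns are treated in Section~\ref{s:crown}, and the disc and the continuum limit in Section~\ref{s:disc}. The Appendix contains two lemmas on stabilizers.

\section{The free field}\label{s:field}

Put $\beta=\sqrt2\,b<1$ and $\lambda=\beta/2+1/\beta$, so that $\hbar=\pi\beta^2$ and $c=1+12\lambda^2$. Classically $\beta\phi=\log F'$, where $\phi$ is the field below and $F$ is the developing map of the boundary. Inner products are linear in the second argument.

\subsection{The vacuum on the line}
Let $\cH$ be the Fock space of $[a_k,a_l^*]=\delta(k-l)$, $k,l>0$, with vacuum vector $\Omega$ and vacuum state $\omega$. Set
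\[
\phi_+(z)=\int_0^\infty e^{ikz}a_k^*\frac{dk}{\sqrt k},\qquad \phi=\phi_++\phi_+^*,\qquad J=\phi'=J_++J_- .
\]
The field $\phi$ is defined on \emph{neutral} test functions, those with $\int f=0$. On them its two-point function is $-\log i(x-y-i0)$. Write $W(f)=e^{i\phi(f)}$ and
\[
\mathsf T=\tfrac12{:}J^2{:}-\lambda J',\qquad T(f)=\frac1{2\pi}\int f\,\mathsf T .
\]
The operators $T(f)$ generate a projective representation $U$ of the compactly supported diffeomorphisms of $\R$, and
\begin{equation}\label{cov}
U(\gamma)\phi(x)U(\gamma)^*=\phi(\gamma(x))+\lambda\log\gamma'(x).
\end{equation}
For an open interval or half-line $I$, let $\cJ(I)$ be the von Neumann algebra generated by the $W(f)$ with neutral $f\in C_c^\infty(I)$. Let $\cV(I)$ be generated by the $U(\gamma)$ with $\gamma$ compactly supported in $I$. We use the following standard facts \cite{BS,CLTW,Ca2}.

\begin{enumerate}
\item[(F1)] $\cV(I)\subset\cJ(I)$, and $\Omega$ is cyclic and separating for $\cJ(I)$. Increasing affine maps act on $\cH$ and fix $\Omega$. The modular group of $(\cJ(\R_\pm),\Omega)$ is the group of dilations.
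\item[(F2)] On $\cH_0=\overline{\operatorname{span}}\,\{U(\gamma)\Omega\}$, the representation $U$ is the restriction of $U_0$, where $S^1=\R\cup\{\infty\}$.
\item[(F3)] In $U_0$ we use the notation $\cV(I)$ for all arcs of $S^1$. The vacuum is cyclic for each $\cV(I)$. The commutant of $\cV(I)$ is the algebra of the complementary open arc (Haag duality). If open arcs cover $I$, their algebras generate an algebra containing $\cV(I)$ (additivity).
\end{enumerate}

\subsection{Zero modes}
To define $\phi$ on all test functions we add operators with $[\phi_0,p]=i$. On $\widehat\cH=L^2(\R,dp)\otimes\cH$ put
\[
\phi(x)=\phi_0+p\,\vartheta(x)+\phi^{\rm osc}(x).
\]
We need two models.

\emph{The line model.} Fix a smooth compactly supported probability density $g_0$. Let $\vartheta(x)=\pi\int\operatorname{sgn}(x-t)g_0(t)\,dt$, and let $\phi^{\rm osc}(f)$ be the vacuum field evaluated on $f-(\int f)g_0$.

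\emph{The circle model.} Let $\vartheta(x)=x$ and $\phi^{\rm osc}(x)=\sum_{k\ge1}k^{-1/2}(a_ke^{-ikx}+a_k^*e^{ikx})$, with $\cH$ now the Fock space of discrete modes. Here $x$ lies on the universal cover of $\R/2\pi\mathbb Z$, and $\phi(x+2\pi)=\phi(x)+2\pi p$. In this model intervals have length less than $2\pi$, and relations between two points are asserted for $|x-y|<2\pi$.

In both models $[\phi(x),\phi(y)]=i\pi\operatorname{sgn}(y-x)$. The operators $T(f)$ are built from $J=\phi'$ as before, and \eqref{cov} holds. They commute with $p$, so $U$ acts in every fiber $\cH_p$ of $\widehat\cH$.

In the line model, the fiber $p=0$ is the vacuum space considered above. In the circle model, $\cH_p$ has lowest weight $h=\frac{c-1}{24}+\frac{p^2}2$ and the character of the Verma module. The latter is irreducible by the Kac determinant formula \cite{KR}, so $\cH_p$ carries $U_h$.

\begin{enumerate}
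\item[(F4)] (Local normality.) The map $W(f)\mapsto W(f)$ extends to an isomorphism of $\cJ(I)$ onto its counterpart on $\widehat\cH$, and on each $\cH_p$, in either model. It takes $U(\gamma)$ to $U(\gamma)$ up to a phase, and the image in $\cH_p$ depends strongly continuously on $p$. In the line model this also holds for half-lines.
\end{enumerate}
We use (F4) to identify these copies of $\cV(I)\subset\cJ(I)$.

Let $\cF(I)$ be generated by all $W(f)$, $f\in C_c^\infty(I)$, on $\widehat\cH$. The automorphisms $\theta_s=\Ad e^{isp}$ act by $\phi\mapsto\phi+s$. If $I_1$ lies to the left of $I_2$, then $\cJ(I_1)$ commutes with $\cF(I_2)$, and $\cJ(I_2)$ with $\cF(I_1)$. If $g\in C_c^\infty(I_1)$ and $\int g=1$, then
\begin{equation}\label{shift}
\Ad W(tg)=\theta_{-\pi t}\quad\text{on }\cF(I_2).
\end{equation}

\begin{lemma}\label{lm:gen}
Remove finitely many points from the line or the circle. The algebras $\cJ(I)$ of the remaining components generate the commutant $\{p\}'$ on $\widehat\cH$.
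\end{lemma}
\begin{proof}
No nonzero element of $H^{-1/2}$ has finite support. So test functions vanishing near the removed points are dense in $H^{1/2}$, and the generated algebra contains every $e^{iJ(f)}$. It also contains $e^{isp}$. On the circle take $f$ constant. On the line take $f$ constant on $\operatorname{supp}g_0$, with homogeneous $H^{1/2}$ norm tending to zero. Finally, the oscillators act irreducibly on $\cH$.
\end{proof}

\subsection{Crossed products}

\begin{lemma}\label{lm:land}
Let $\tau$ be a continuous action of $\R^k$ on a von Neumann algebra $\mathcal A$. Let $u_s$ be a continuous unitary representation of $\R^k$ in $\mathcal A$ with $\tau_t(u_s)=e^{i\kappa\,s\cdot t}u_s$, $\kappa\neq0$. Then the fixed point algebra $\mathcal A^\tau$ and the $u_s$ generate $\mathcal A$. If a von Neumann subalgebra $\cB\subset\mathcal A^\tau$ is normalized by the $u_s$ and generates $\mathcal A$ together with them, then $\cB=\mathcal A^\tau$.
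\end{lemma}
\begin{proof}
By Landstad's theorem \cite{La,Ta}, $\mathcal A=\mathcal A^\tau\rtimes\R^k$ and $\tau$ is the dual action. The subalgebra generated by $\cB$ and the $u_s$ is $\cB\rtimes\R^k$, and its fixed point algebra under the dual action is $\cB$.
\end{proof}

For example, taking $u_s=W(sg)$ with $\int g=1$ gives $\cF(I)^\theta=\cJ(I)$.

\section{The vacuum module fills the Fock space}\label{s:cyclic}

In this section we work on the vacuum space $\cH$ of the line, and $\beta$ may be any positive number. Let $e$ be the projection onto $\cH_0$. It commutes with every $T(f)$ and with affine maps.

\begin{lemma}\label{lm:one}
The one-particle subspace of $\cH$ is contained in $\cH_0$.
\end{lemma}
\begin{proof}
We use the differential equation of a degenerate field \cite{BPZ}. Put $\alpha=\beta/2$, so that $\lambda=\alpha+1/(2\alpha)$. For $z,w$ in the upper half-plane and $\eta$ in the lower one, define
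\[
\chi=e^{\alpha\phi_+(z)-\alpha\phi_+(w)}\Omega,\qquad k(\eta)=(1-e)J_+(\bar\eta)\Omega,
\]
\[
F(\eta,z,w)=(z-w)^{\alpha^2}\la k(\eta),\chi\ra .
\]
The function $F$ is holomorphic for $z\neq w$, after a local choice of the power. Consider $G(x)=(z-w)^{\alpha^2}\la k(\eta),\mathsf T(x)\chi\ra$.

Since $[J_-(x),\phi_+(z)]=-1/(x-z)$, we have
\begin{equation}\label{Tchi}
\mathsf T(x)\chi=\Bigl(\tfrac12(J_++j)^2-\lambda(J_++j)'\Bigr)(x)\,\chi,\qquad j(x)=\frac{\alpha}{x-w}-\frac{\alpha}{x-z}.
\end{equation}
So $G$ extends meromorphically to $\im x>0$, with poles at $z$ and $w$. As a distribution on the real line, $G(x)$ also equals $(z-w)^{\alpha^2}\la(1-e)\mathsf T(x)J_+(\bar\eta)\Omega,\chi\ra$, because $e$ commutes with $T(f)$. Here
\[
\mathsf T(x)J_+(\bar\eta)\Omega=\bigl(\tfrac12J_+(x)^2-\lambda J_+'(x)\bigr)J_+(\bar\eta)\Omega-\frac{J_+(x)\Omega}{(x-\bar\eta)^2}+(\text{a multiple of }\Omega).
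\]
This continues $G$ to $\im x<0$, where it differs from $-F(x,z,w)/(x-\eta)^2$ by a holomorphic function. Hence $G$ is meromorphic on $\C$.

The norms of $J_+(x)\Omega$ and $J'_+(x)\Omega$ are constant multiples of $(\im x)^{-1}$ and $(\im x)^{-2}$. Therefore $|G(x)|\le C|\im x|^{-2}$ for large $|x|$. Averaging the subharmonic function $\log|G|$ over the disc of radius $|x|/2$ about $x$ shows that $G(x)\to0$ at infinity. So $G$ is the sum of its principal parts. Those at $\eta$ and $z$ are
\[
-\frac{F}{(x-\eta)^2}-\frac{\partial_\eta F}{x-\eta},\qquad -\frac{\Delta F}{(x-z)^2}-\frac{\partial_zF}{x-z},\qquad \Delta=\alpha\lambda-\frac{\alpha^2}2=\frac{1+\alpha^2}2 .
\]
Put $R(x)=J_+(x)-\alpha/(x-z)$. The constant Laurent coefficient of the operator in \eqref{Tchi} at $x=w$ is $\frac12R(w)^2+(\alpha-\lambda)R'(w)$. The derivative $\partial_w$ acts on $(z-w)^{\alpha^2}\chi$ as $-\alpha R(w)$. Since $\lambda-\alpha=1/(2\alpha)$, the constant coefficient of $G$ at $w$ is $\partial_w^2F/(2\alpha^2)$. Comparing the two descriptions of $G$ gives
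\[
\frac{\partial_w^2F}{2\alpha^2}+\frac{F}{(w-\eta)^2}+\frac{\partial_\eta F}{w-\eta}+\frac{\Delta F}{(w-z)^2}+\frac{\partial_zF}{w-z}=0 .
\]

By affine invariance, $F=(z-\eta)^{\alpha^2-1}f(s)$ with $s=(w-z)/(z-\eta)$. The equation becomes
\[
\frac{f''}{2\alpha^2}-\Bigl(\frac1s+\frac1{1+s}\Bigr)f'+\Bigl(\frac{\Delta}{s^2}+\frac1{(1+s)^2}+\frac{\alpha^2-1}{s(1+s)}\Bigr)f=0 .
\]
Its exponents at $s=0$ are $\alpha^2$ and $1+\alpha^2$, and substitution shows that $s^{1+\alpha^2}(1+s)^{2\alpha^2}$ is a solution. Since $\la k(\eta),\Omega\ra=0$, we have $f=O(s^{1+\alpha^2})$. So $f$ is a multiple of this solution.

Take $\eta=-i$, $z=i$ and $w=i(1+2s)$ with $s>0$. Fixing the constant by the derivative at $s=0$, we obtain
\[
\la k(-i),\chi\ra=-2i\alpha\,\|k(-i)\|^2\,s(1+s)^{2\alpha^2},\qquad\text{while}\quad \|\chi\|^2=\Bigl(\frac{(1+s)^2}{1+2s}\Bigr)^{\alpha^2}.
\]
As $s\to\infty$, the Cauchy--Schwarz inequality forces $k(-i)=0$. By affine invariance $J_+(z)\Omega\in\cH_0$ for all $z$, and these vectors are total in the one-particle space.
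\end{proof}

\begin{theorem}\label{th:cyclic}
For $c\ge25$ we have $\cH_0=\cH$, and $\cV(I)=\cJ(I)$ for every half-line $I$.
\end{theorem}
\begin{proof}
The subalgebra $\cV(\R_-)\subset\cJ(\R_-)$ is invariant under the modular group, and $\overline{\cV(\R_-)\Omega}=\cH_0$. By Takesaki's theorem \cite{Ta} there is a conditional expectation $E:\cJ(\R_-)\to\cV(\R_-)$ with $E(a)e=eae$. Let $f\in C_c^\infty(\R_+)$ be real and $a\in\cJ(\R_-)$. By locality and Lemma~\ref{lm:one},
\[
J(f)\,e\,a\Omega=E(a)J(f)\Omega=e\,a\,J(f)\Omega=e\,J(f)\,a\Omega .
\]
The space $\cJ(\R_-)\Omega$ is a core for $J(f)$. Indeed, its closure in the graph norm contains all derivatives of its coherent vectors, and these span a core for the square root of the number operator.

Hence $e$ commutes with $\cJ(\R_+)$, for which $\Omega$ is cyclic. So $e=1$ and $E$ is the identity. The same argument applies to $\R_+$, and the other half-lines are translates.
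\end{proof}

From now on we identify $\cH$ with the space of $U_0$.

\begin{corollary}\label{cor:irr}
For every bounded interval $I$ we have $\cJ(I)\cap\cV(I)'=\C$.
\end{corollary}
\begin{proof}
An element of the intersection commutes with the algebras $\cV$ of $I$ and of the two complementary half-lines. By Lemma~\ref{lm:A1} it commutes with the stabilizer of three points, and by Lemma~\ref{lm:A2} it is a scalar.
\end{proof}

\section{The quantum length of an interval}\label{s:length}

We now define $Q(I)=\int_I{:}e^{\beta\phi(x)}{:}\,dx$ on $\widehat\cH$, in either model.

\subsection{A symmetric operator}
Call a unit vector $\psi$ \emph{Gaussian} if its state is quasi-free, with a smooth mean and with a covariance $C(x,y)$ that differs from $-\log i(x-y-i0)$ by a smooth function. An example is $\widehat\Omega=\xi\otimes\Omega$, where $\xi$ is a Gaussian function of $p$. The class is invariant under all $W(f)$, $U(\gamma)$ and $e^{isp}$. Its span $\cD$ is therefore dense. Put $\cD_I=\operatorname{span}\cF(I)'\cD$.

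For a smooth probability density $\rho$, define the positive operator
\[
V[\rho]=\exp\Bigl(\beta\phi(\rho)+\frac{\beta^2}2\iint\rho(s)\rho(t)\log|s-t|\,ds\,dt\Bigr).
\]
An \emph{approximation} on $I$ is a family $Q_\epsilon=\int_Iw_\epsilon(x)V[\rho^\epsilon_x]\,dx$, $\epsilon\to0$, of the following kind. The density $\rho_x^\epsilon$ is supported in $I\cap[x-K\epsilon,x+K\epsilon]$ and is bounded by $K/\epsilon$, for a constant $K$. The weights $w_\epsilon\ge0$ are uniformly bounded and tend to $1$ almost everywhere.

\begin{lemma}\label{lm:S}
For $\psi\in\cD_I$ the limit $S_I\psi=\lim Q_\epsilon\psi$ exists and is independent of the approximation. The operator $S_I$ is nonzero, symmetric and positive. It commutes with the unitaries of $\cF(I)'$, and
\[
U(\gamma)S_IU(\gamma)^*=S_{\gamma I},\qquad\theta_s(S_I)=e^{\beta s}S_I .
\]
If a point cuts $I$ into $I_1$ and $I_2$, then $S_I=S_{I_1}+S_{I_2}$ on $\cD_I$.
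\end{lemma}
\begin{proof}
This is the second moment argument for multiplicative chaos \cite{Kah}. Let $\psi$ be Gaussian. The numbers $m_\epsilon(x)=\la\psi,V[\rho^\epsilon_x]\psi\ra$ converge boundedly to a smooth positive function $m(x)$. For two approximations,
\[
\la V[\rho_x^\epsilon]\psi,V[\tilde\rho_y^{\delta}]\psi\ra=m_\epsilon(x)\,\tilde m_\delta(y)\exp\bigl(\beta^2C(\rho^\epsilon_x,\tilde\rho^\delta_y)\bigr).
\]
The right side is bounded by a constant times $|x-y|^{-\beta^2}$, and it converges for $x\ne y$. Since $\beta<1$, dominated convergence shows that $\la Q_\epsilon\psi,\tilde Q_\delta\psi\ra$ has a limit that does not depend on the two approximations. So the vectors converge to a common limit, and $\la\psi,S_I\psi\ra=\int_Im>0$.

Each $V[\rho^\epsilon_x]$ is affiliated with $\cF(I)$. This extends the convergence to $\cD_I$ and gives the commutation with $\cF(I)'$. Positivity and the action of $\theta_s$ pass to the limit.

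By \eqref{cov}, $U(\gamma)V[\rho^\epsilon_x]U(\gamma)^*$ equals $V[\gamma_*\rho^\epsilon_x]$ times a number that tends uniformly to $\gamma'(x)^{\beta\lambda-\beta^2/2}=\gamma'(x)$. Thus $U(\gamma)$ takes approximations on $I$ to approximations on $\gamma I$. Finally, the sum of approximations on $I_1$ and $I_2$ is an approximation on $I$.
\end{proof}

\subsection{Self-adjointness and the Weyl relations}
Corollary~\ref{cor:irr} replaces any further estimate.

\begin{theorem}\label{th:Q}
The operator $S_I$ has exactly one positive self-adjoint extension $Q(I)$. It is injective and affiliated with $\cF(I)$. Put $\ell(I)=\log Q(I)$.
\begin{enumerate}
\item[(i)] $U(\gamma)Q(I)U(\gamma)^*=Q(\gamma I)$ and $\theta_s(Q(I))=e^{\beta s}Q(I)$.
\item[(ii)] If a point cuts $I$ into $I_1$ and $I_2$, then $Q(I)=Q(I_1)+Q(I_2)$.
\item[(iii)] If $I_1$ lies to the left of $I_2$, then $[\ell(I_1),\ell(I_2)]=i\hbar$.
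\item[(iv)] In the circle model, $\ell(I+2\pi)=\ell(I)+2\pi\beta p$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Krein's theorem \cite{AS}, all positive self-adjoint extensions of $S_I$ lie between a smallest one $A_0$ and a largest one $A_1$. These two are canonical, so they inherit the symmetries in Lemma~\ref{lm:S}. Each $A_j$ is therefore affiliated with $\cF(I)$, commutes with $\cV(I)$, and satisfies $\theta_s(A_j)=e^{\beta s}A_j$.

The projection onto $\ker A_j$ lies in $\cF(I)^\theta\cap\cV(I)'=\cJ(I)\cap\cV(I)'=\C$. Since $S_I\ne0$, the operator $A_j$ is injective. For the same reason $A_1^{it}A_0^{-it}$ is a scalar, so $A_1$ is a multiple of $A_0$. Both extend $S_I\neq0$, hence they are equal.

Uniqueness gives (i). It also gives (ii), because the form sum is a positive self-adjoint extension of $S_I$.

Choose $g\in C_c^\infty(I)$ with $\int g=1$. By (i),
\begin{equation}\label{factor}
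Q(I)^{it}=u_t\,W(\beta tg),\qquad u_t\in\cF(I)^\theta=\cJ(I).
\end{equation}
Together with \eqref{shift}, this shows that $\Ad Q(I_1)^{it}$ acts on $\cF(I_2)$ as $\theta_{-\pi\beta t}$. It therefore multiplies $Q(I_2)$ by $e^{-\hbar t}$, which is (iii).

For (iv), conjugation by $e^{i\pi p^2}$ takes $\phi(x)$ to $\phi(x+2\pi)$, and hence $Q(I)$ to $Q(I+2\pi)$. By (i), $[\ell(I),p]=i\beta$, so this conjugation adds $2\pi\beta p$ to $\ell(I)$.
\end{proof}

By \eqref{factor}, $\tau^I_t=\Ad Q(I)^{it}$ is an automorphism of $\cJ(I)$. It does not depend on the model or on $g_0$. Indeed, $\Ad W(\beta tg)$ acts on $\cJ(I)$ in the same way in all models. By Corollary~\ref{cor:irr}, $u_t$ is then determined up to a phase by the condition that $\tau_t^I$ fixes $\cV(I)$ pointwise.

Cut $I$ into a left part $I_1$ and a right part $I_2$, and put $r_I=\ell(I_2)-\ell(I_1)$. The unitary $e^{isr_I}$ lies in $\cF(I)^\theta=\cJ(I)$. By (iii), conjugation by it multiplies both $Q(I_1)$ and $Q(I_2)$ by $e^{\hbar s}$. By (ii) it does the same to $Q(I)$. Thus
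\begin{equation}\label{eigen}
\tau^I_t(e^{isr_I})=e^{-i\hbar st}e^{isr_I}.
\end{equation}

\section{The Virasoro algebra as a commutant}\label{s:screen}

Let $I$ be a bounded interval of the line, and let $m$ be a M\"obius map whose pole is not in $\bar I$. Define $\alpha_m:\cJ(I)\to\cJ(mI)$ as $\Ad U(\gamma)$, where $\gamma$ is compactly supported and equals $m$ near $\bar I$.

\begin{lemma}\label{lm:mob}
If $a\in\cJ(I)$ commutes with $Q(I)$, then $\omega(\alpha_m(a))=\omega(a)$.
\end{lemma}
\begin{proof}
This is clear for affine $m$. Let $m$ have its pole at $u\in\R\setminus\bar I$. For neutral $f\in C_c^\infty(I)$ put
\[
L(\zeta)=-\int f(t)\log(\zeta-t)\,dt .
\]
This function is holomorphic off $\bar I$ and vanishes at infinity. The vacuum covariance of neutral test functions is M\"obius invariant, and $\log m'(x)=-2\log|x-u|+\mathrm{const}$. So $\omega_u=\omega\circ\alpha_m$ depends only on $u$:
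\[
\omega_u(W(f))=e^{2i\lambda L(u)}\,\omega(W(f)).
\]
It is the state of a coherent vector that can be chosen to depend smoothly on $u$. Hence $\partial_u\omega_u$ is a normal functional on $\cJ(I)$. Also $\omega_u\to\omega$ in norm as $u\to\pm\infty$.

Use the line model with $g_0$ supported to the left of $\bar I$. On $I\times I$ the covariance of $\widehat\Omega$ is
\[
-\log i(x-y-i0)+v(x)+v(y)
\]
with a smooth real function $v$. Applying a suitable $e^{iJ(k)}$ to $\widehat\Omega$, we obtain a Gaussian vector $\psi$ with the same covariance and with mean $-\beta v(x)-\frac2\beta\log|x-u|$ on $I$. For this vector the function of Lemma~\ref{lm:S} is $|x-u|^{-2}$. In the Gaussian expectations below the terms with $v$ cancel, and we find
\begin{align*}
&\la Q(I)\psi,W(f)\psi\ra-\la\psi,W(f)Q(I)\psi\ra\\
&\qquad=\omega(W(f))\,e^{2iL(u)/\beta}\int_I\frac{e^{i\beta L(x-i0)}-e^{i\beta L(x+i0)}}{(x-u)^2}\,dx .
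\end{align*}
The integral is a counterclockwise contour integral around $\bar I$. Its integrand is $O(\zeta^{-2})$ at infinity, so it equals $-2\pi i\,\partial_ue^{i\beta L(u)}$. Since $\beta+2/\beta=2\lambda$, we have proved
\begin{equation}\label{ward}
\la Q(I)\psi,a\psi\ra-\la\psi,aQ(I)\psi\ra=-\frac{i\pi\beta}{\lambda}\,\partial_u\omega_u(a)
\end{equation}
for $a=W(f)$. Both sides are normal in $a$, so \eqref{ward} holds on all of $\cJ(I)$.

If $a$ commutes with $Q(I)$, the left side vanishes. Then $\omega_u(a)$ is constant on each of the two half-lines of $\R\setminus\bar I$, and equals its limit $\omega(a)$.
\end{proof}

\begin{theorem}\label{th:screen}
The algebra $\cV(I)$ consists exactly of the elements of $\cJ(I)$ that commute with $Q(I)$. The algebra $\cJ(I)$ is generated by $\cV(I)$ and the unitaries $e^{isr_I}$, and these normalize $\cV(I)$.
\end{theorem}
\begin{proof}
We know that $\cV(I)$ commutes with $Q(I)$. Conversely, let $a\in\cJ(I)$ commute with $Q(I)$. Let $m$ be a M\"obius map with pole $u\notin\bar I$, where $u=\infty$ is allowed. On $\cV(I)$ we have $\alpha_m=\Ad U_0(m)$, and $U_0(m)\Omega=\Omega$. Lemma~\ref{lm:mob}, applied to $v_1^*av_2$ with $v_1,v_2\in\cV(I)$, gives
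\[
\la v_1\Omega,av_2\Omega\ra=\la U_0(m)v_1\Omega,\alpha_m(a)U_0(m)v_2\Omega\ra .
\]
By Theorem~\ref{th:cyclic} and (F3), $\cV(I)\Omega$ is dense in $\cH$. Hence $U_0(m)aU_0(m)^*=\alpha_m(a)\in\cJ(mI)$.

The algebra $\cJ(mI)$ commutes with $\cV(K)$ for every bounded $K$ disjoint from $mI$. So $a$ commutes with $\cV(K)$ for every arc $K$ that is disjoint from $I$ and does not have $u$ in its closure. As $u$ varies, these arcs cover the complement of $\bar I$ in $S^1$. Additivity and Haag duality give $a\in\cV(I)$.

The second statement follows from \eqref{eigen} and Lemma~\ref{lm:land}.
\end{proof}

\section{Quantum crowns}\label{s:crown}

\subsection{The commutant of a stabilizer}
We treat both models together. In the circle model, let $n\ge2$ and lift $X$ to an increasing sequence with $x_{j+n}=x_j+2\pi$. Put $N=n$. In the line model, let $X=\{x_1<\dots<x_{n-1},\infty\}$ with $n\ge3$, and put $N=n-2$. In both cases write
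\[
I_j=(x_j,x_{j+1}),\qquad\ell_j=\ell(I_j),\qquad y_j=\ell_j-\ell_{j-1}.
\]
By \eqref{factor}, $e^{ity_j}$ is a product of local operators and a neutral Weyl operator. It therefore acts in every fiber $\cH_p$, strongly continuously in $p$. Consequently an identity between such unitaries on $\widehat\cH$ holds in every fiber.

Let $\widehat\cB$ be the algebra on $\widehat\cH$ generated by the $\cV(I)$, where $I$ runs over the components of $S^1\setminus X$. Let $\cB_p$ be the corresponding algebra on $\cH_p$.

\begin{proposition}\label{pr:comm}
For every $p$, the commutant $\cB_p'$ is generated by $y_2,\dots,y_N$.
\end{proposition}
\begin{proof}
Let $\mathcal A=\{p\}'$ and $\tau_t=\Ad\prod_{j=1}^Ne^{it_j\ell_j}$. The commutators of $p,\ell_1,\dots,\ell_N$ are scalars, so $\tau$ is an action of $\R^N$ on $\mathcal A$. It fixes $\widehat\cB$ pointwise.

The unitaries $u_s=\prod_je^{is_jr_{I_j}}$ form a representation of $\R^N$, since the algebras $\cJ(I_j)$ commute with one another. They normalize $\widehat\cB$ by Theorem~\ref{th:screen} and locality. By \eqref{eigen}, $\tau_t(u_s)=e^{-i\hbar s\cdot t}u_s$.

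The algebra generated by $\widehat\cB$ and the $u_s$ contains every $\cJ(I_j)$, by Theorem~\ref{th:screen}. In the line model it also contains the algebras $\cJ$ of the two half-lines, by Theorem~\ref{th:cyclic} and (F4). By Lemma~\ref{lm:gen} it is all of $\mathcal A$. Lemma~\ref{lm:land} now gives $\widehat\cB=\mathcal A^\tau$, that is,
\[
\widehat\cB\,'=\{p,\ell_1,\dots,\ell_N\}'' .
\]

Apply Lemma~\ref{lm:land} again, to this algebra, the action $\theta$, the unitaries $e^{it\ell_1}$, and the subalgebra $\{p,y_2,\dots,y_N\}''$. We get
\[
\widehat\cB\,'\cap\{p\}'=\{p,y_2,\dots,y_N\}'' .
\]
Decomposing over $p$ proves the proposition for almost every $p$.

By \eqref{factor}, $e^{it\ell_1}$ is given by unitaries $\cH_p\to\cH_{p+\beta t}$ that depend continuously on $p$. They carry $\cB_p$ onto $\cB_{p+\beta t}$ and shift each $y_j$ by a constant. So the statement for one value of $p$ implies it for all.
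\end{proof}

\subsection{Proof of Theorem~\ref{th:crown}(a),(b)}
Take the fiber $p=P/(2\pi\beta)$ of the circle model. Its lowest weight is $\frac{c-1}{24}+\frac{P^2}{8\pi\hbar}$. Put $y^X_{x_j}=y_j$.

Theorem~\ref{th:Q}(iv) gives $y_{j+n}=y_j$ and $y_1+\dots+y_n=2\pi\beta p=P$. Part (iii) gives the commutators in \eqref{crown} for $n\ge3$, and for $n=2$ they follow from $y_1+y_2=P$. Part (i) gives covariance.

Removing $x_j$ replaces $e^{\ell_{j-1}}$ and $e^{\ell_j}$ by their sum. By \eqref{dilog} this sum equals
\[
\Phi(y_j)e^{\ell_{j-1}}\Phi(y_j)^{-1}=\Phi(-y_j)^{-1}e^{\ell_j}\Phi(-y_j).
\]
For $n\geq3$ the operator $y_j$ commutes with $\ell_{j-2}$ and with $\ell_{j+1}$. Therefore
\begin{equation}\label{conj}
y'_{j-1}=\Phi(y_j)\,y_{j-1}\,\Phi(y_j)^{-1},\qquad y'_{j+1}=\Phi(-y_j)^{-1}y_{j+1}\,\Phi(-y_j).
\end{equation}
By \eqref{dilog} again, this is \eqref{remove}. This proves (a).

By Lemma~\ref{lm:A1}, $U_h(G_X)''=\cB_p$, so Proposition~\ref{pr:comm} identifies the commutant. The commutator form \eqref{crown} on $y_2,\dots,y_n$ is nondegenerate for odd $n$. For even $n$ its kernel is spanned by the Casimir $y_2+y_4+\dots+y_n$. Conjugation by $e^{isr_{I_1}}$ shifts the Casimir by $\pm\hbar s$, so its spectral measure is equivalent to Lebesgue measure. The Stone--von Neumann theorem gives the stated isomorphism types. \qed

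\section{The disc and the continuum limit}\label{s:disc}

\subsection{Proof of Theorem~\ref{th:disc}(a),(b)}
In the fiber $p=0$ of the line model put
\[
Z(x_1,x_2,x_3,\infty)=\ell((x_2,x_3))-\ell((x_1,x_2)).
\]
By Proposition~\ref{pr:comm} and Lemma~\ref{lm:A1}, this operator generates the commutant of the stabilizer of its four points. Its spectral measure is equivalent to Lebesgue measure, as in the previous proof. We can therefore define $Z$ on all positively ordered quadruples by covariance under $U_0$. By Theorem~\ref{th:Q}(i) this agrees with the formula above whenever the last point is $\infty$.

By Haag duality, $Z$ is affiliated with $\cV(I)$ whenever its four points lie in $\bar I$. Two quadrilaterals with disjoint interiors are separated by a chord, so their operators commute.

Given five points, we may assume $x_5=\infty$. Then $Z_{1235}=y_2$ and $Z_{2345}=y_3$, so $[Z_{1235},Z_{2345}]=i\hbar$. The computation leading to \eqref{conj} gives
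\begin{align}
Z_{1245}&=\Phi(Z_{2345})\,Z_{1235}\,\Phi(Z_{2345})^{-1},\label{flipa}\\
Z_{1345}&=\Phi(-Z_{1235})^{-1}Z_{2345}\,\Phi(-Z_{1235}).\label{flipb}
\end{align}
The first formula is \eqref{pent}.

It remains to prove antisymmetry. The operators $Z_{1234}$ and $Z_{2341}$ generate the same abelian algebra. So $Z_{2341}=\varphi(Z_{1234})$ for a measurable function $\varphi$, which by covariance does not depend on the points. Put $A=Z_{2345}$ and $B=Z_{1245}$. By \eqref{flipa}, $[A,B]=-i\hbar$. The first relation in \eqref{pent}, written for $(x_3,x_4,x_5,x_1,x_2)$, says that
\[
[\varphi(A),\varphi(\varphi(B))]=i\hbar .
\]
In particular $\Ad e^{it\varphi(A)}$ is an automorphism of $\{B\}''\cong L^\infty(\R)$. It commutes with the translations $\Ad e^{isA}$, so it is itself a translation. Since $A$ and $B$ generate a factor, $e^{it\varphi(A)}$ is a scalar multiple of some $e^{isA}$. Hence $\varphi$ is affine. By the two commutators, the cube of its slope is $-1$, so $\varphi(x)=d-x$ for a constant $d$.

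Now \eqref{flipb}, written for $(x_3,x_4,x_5,x_1,x_2)$, reads
\[
Z_{1235}=\Phi(A-d)^{-1}Z_{1245}\,\Phi(A-d).
\]
Comparing with \eqref{flipa}, we see that $\Phi(A-d)^{-1}\Phi(A)$ commutes with $Z_{1235}$. So $\Phi(x)/\Phi(x-d)$ is constant. Since $\Phi(-\infty)=1$ and $\Phi$ is not constant, $d=0$. This proves (a).

For (b), move one vertex to $\infty$. For the triangulation in which all diagonals end at that vertex, the claim is Proposition~\ref{pr:comm}. A flip changes the sign of the operator $Z$ of the flipped diagonal. By \eqref{flipa}, it conjugates the operators of the neighboring diagonals by functions of $Z$, and it leaves the others unchanged. So flips preserve the generated algebra, and they connect all triangulations. \qed

\subsection{The continuum limit}
Let $\mathcal X(I)\subset\cV(I)$ be the algebra generated by the operators $Z$ with all points in $I$. This is a M\"obius covariant subnet of the Virasoro net, and it is not $\C$. By a theorem of Carpi \cite{Ca1}, the only such subnets are $\C$ and the Virasoro net itself. Hence $\mathcal X(I)=\cV(I)$, which is Theorem~\ref{th:disc}(c).

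By (F4), each $e^{itZ}$ also acts on the space of $U_h$, $h\ge(c-1)/24$. Suppose that the four points of $Z$ belong to $X_m$. Then $e^{itZ}$ commutes with $\cV(I)$ for every component $I$ of $S^1\setminus X_m$. By Proposition~\ref{pr:comm}, it lies in the algebra generated by the $y_x^{X_m}$.

By covariance, $e^{itZ}$ depends strongly continuously on the four points. So the algebra generated by all $y^{X_m}_x$ contains every $e^{itZ}$, and hence every $\cV(I)$. Since $U_h$ is irreducible, it contains all bounded operators. This proves Theorem~\ref{th:crown}(c). \qed

\section{Concluding remarks}

The following questions are not settled here.
\begin{itemize}
\item We expect Theorems~\ref{th:crown} and~\ref{th:disc} to hold for $25\le c\le28$ as well. Theorem~\ref{th:cyclic} covers this range. The missing step is the construction of $Q(I)$: for $\beta\ge1$ the second moment in Lemma~\ref{lm:S} is infinite.
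\item The lowest weights $0<h<(c-1)/24$ should correspond to discs with a cone point and $n$ bordered cusps.
\item Theorem~\ref{th:screen} and \eqref{eigen} present $\cJ(I)$ as the crossed product $\cV(I)\rtimes\R$. This may give access to the Connes fusion of Virasoro modules, and through it to Verlinde's correspondence for surfaces of higher genus.
\item The action of \cite{Ch}, $\sum_j\log(2\cosh(y_j/2))$, now has a quantum version on a Virasoro module. Its relation to $L_0$ in the joint limit $b\to0$, $n\to\infty$ remains to be understood.
\end{itemize}

\appendix
\section{Two lemmas on stabilizers}

The second lemma is due to Weiner \cite{We}, and the first is implicit in his treatment of the problem. We include proofs for completeness.

\begin{lemma}\label{lm:A1}
In every $U_h$, the algebra $U_h(G_X)''$ is generated by the diffeomorphisms supported in the components of $S^1\setminus X$.
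\end{lemma}
\begin{proof}
Let $f$ be a smooth real vector field that vanishes on $X$. The only elements of $H^{-3/2}$ supported on $X$ are combinations of delta functions. By the Hahn--Banach theorem, $f$ is a limit in $H^{3/2}$ of smooth real fields $f_k$ that vanish near $X$.

If $\psi$ is an eigenvector of $L_0$, the vectors $L_m\psi$ are orthogonal and $\|L_m\psi\|\le C_\psi(1+|m|)^{3/2}$. Hence $T(f_k)\psi\to T(f)\psi$. The eigenvectors span a common core, so $e^{iT(f_k)}\to e^{iT(f)}$ strongly. Thus $e^{iT(f)}$ lies in the generated algebra.

Every $\gamma\in G_X$ is joined to the identity by linear interpolation inside $G_X$. It is therefore a $C^\infty$ limit of products of flows of such fields $f$.
\end{proof}

\begin{lemma}\label{lm:A2}
If $|X|=3$, then $U_0(G_X)'=\C$.
\end{lemma}
\begin{proof}
Every diffeomorphism is a product $gm$ with $g\in G_X$ and $m$ M\"obius. Hence $\Omega$ is cyclic for $U_0(G_X)$. Moreover, every $a\in U_0(G_X)'$ satisfies $\la U_0(\gamma)\Omega,aU_0(\gamma)\Omega\ra=\la\Omega,a\Omega\ra$ for all $\gamma$.

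Differentiating at the identity, we find that all iterated commutators of $a$ with the generators $L_m$ have zero vacuum expectation. Taking only generators with $m>0$ shows that $a\Omega$ is orthogonal to all proper descendants of $\Omega$. So $a\Omega\in\C\Omega$, and $a$ is a scalar by cyclicity.
\end{proof}

\end{document}
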